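\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Observation}
\newtheorem{algorithm}[thm]{Algorithm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mD}{\mathcal D}
\newcommand{\mL}{\mathcal L}
\newcommand{\mN}{\mathcal N}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\mT}{\mathcal T}
\newcommand{\mU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\newcommand{\termdefine}[1]{\textbf{#1}}

\begin{document}
\title{An asymptotic formula for the $n$-queens problem}
\author{Claude}
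\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mQ(n)$ count the placements of $n$ non-attacking queens on an $n\times n$ chessboard. Simkin proved that $\mQ(n)=((1+o(1))ne^{-\alpha})^n$, where $\alpha\approx1.944$. We prove that $\mQ(n)=(C+O(1/n))\sqrt n\,(ne^{-\alpha})^n$, and we express the constant $C>0$ in terms of a Fredholm determinant. The proof compares the number of ways to complete a partial configuration with an explicit prediction, and has two stages. First, a random greedy algorithm guided by the prediction reduces the problem to boards on which every diagonal is likely to stay empty. On such boards we then deform the queens into rooks, which can be counted exactly.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

A set of $n$ positions on the $n\times n$ chessboard is an \termdefine{$n$-queens configuration} if no two of them share a row, a column or a diagonal. We write $\mQ(n)$ for the number of these configurations. The question of its size goes back to the middle of the nineteenth century; its history is surveyed by Bell and Stevens \cite{BS}.

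Luria and Simkin \cite{LS} and, independently, Bowtell and Keevash \cite{BK} proved that $\mQ(n)\geq((1-o(1))ne^{-3})^n$. This settled a conjecture of Rivin, Vardi and Zimmermann \cite{RVZ}. The gap between this bound and Luria's upper bound \cite{Luria} was closed by Simkin \cite{Simkin}, who showed that there is a constant $\alpha$, now called the $n$-queens constant, such that
\begin{equation}\label{eq:simkin}
\mQ(n)=\left((1+o(1))\frac n{e^\alpha}\right)^n.
\end{equation}
Nobel, Agrawal and Boyd \cite{NAB} computed that $1.9440007<\alpha<1.9440011$. To our knowledge \eqref{eq:simkin}, which determines $\mQ(n)$ up to a factor $e^{o(n)}$, is the most precise estimate in the literature.

We determine $\mQ(n)$ up to a factor $1+O(1/n)$.

\begin{thm}\label{thm:main}
With $\alpha$ and $C>0$ given by \eqref{eq:constants} below,
\[
\mQ(n)=\left(C+O\left(\frac1n\right)\right)\sqrt n\left(\frac n{e^\alpha}\right)^n.
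\]
\end{thm}

In particular, the leading term does not depend on the arithmetic of $n$. Moreover $\mQ(n+1)/(n\mQ(n))\to e^{-\alpha}$, so $\mQ(n)$ is eventually increasing.

We now describe the constants. Let $J=[-1/2,1/2]$. We show in Proposition \ref{prop:shape} that there is exactly one pair of positive, even, continuous functions $a:J\to\R$ and $b:[-1,1]\to\R$ for which $\rho(x,y)\coloneqq a(x)a(y)b(x+y)b(x-y)$ satisfies
\begin{equation}\label{eq:EL}
\int_J\rho(x,y)\,dy=1\quad(x\in J),\qquad b(z)+\int_{J\cap(z-J)}\rho(x,z-x)\,dx=1\quad(|z|\leq1).
\end{equation}
These are the Euler--Lagrange equations of the variational problem in \cite{Simkin}. Let $\Omega$ be the space of rows $x=z$, columns $y=z$, and diagonals $x\pm y=z$ that meet $J^2$, where each diagonal appears twice, once in black and once in white. Rows and columns carry the measure $dz$, and each of the four families of diagonals carries the measure $dz/2$. For $\ell,\ell'\in\Omega$, let $K(\ell,\ell')=\rho(x,y)$ if $\ell$ and $\ell'$ are not parallel, cross at $(x,y)\in J^2$, and are not diagonals of different colors. Otherwise let $K(\ell,\ell')=0$. We will see that $-1$ is a simple eigenvalue of the integral operator $K$ on $L^2(\Omega)$, and that all other eigenvalues $\mu$ are larger. Put $\mD=\prod_{\mu\neq-1}(1+\mu)e^{-\mu}$, with multiplicities. Then
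\begin{equation}\label{eq:constants}
\alpha=3+2\int_J\log a+2\int_{-1}^1\log b,\qquad C=\sqrt{\frac{4\pi}{e\mD}}\,\exp\left(-\frac32\int_{J^2}\rho^2\right).
\end{equation}
Our proof does not use \eqref{eq:simkin}. Comparing the two results shows that this $\alpha$ is the $n$-queens constant.

Simkin also proved that random configurations have a macroscopic limit shape \cite{Simkin}. Our method describes them on the scale of single squares. Let $x_i=(i-1/2)/n-1/2$.

\begin{thm}\label{thm:local}
Fix $m$, and let $S$ be a set of $m$ mutually non-attacking positions. Uniformly in $S$, the probability that a uniformly random $n$-queens configuration contains $S$ is
\[
\left(1+O\left(\frac1n\right)\right)\prod_{(i,j)\in S}\frac{\rho(x_i,x_j)}n.
\]
\end{thm}

Formulas of comparable precision are known for some related problems. McCullagh \cite{McCullagh} gave a determinantal approximation for permanents of doubly stochastic matrices, that is, for weighted counts of rooks. Our prediction is modeled on it. Eberhard, Manners and Mrazovi\'c used variants of the circle method to count toroidal semiqueens configurations \cite{EMM1} and transversals of quasirandom Latin squares \cite{EMM2} up to a factor $1+o(1)$. For \emph{partial} toroidal queens configurations, Lee \cite{Lee} recently found the first sublinear term in the logarithm of the count.

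Here is an outline of the proof. In Section \ref{sec:tilings} we define a weighted count $Z$ of the configurations on a sub-board, and a prediction $\Phi$ for it. In Section \ref{sec:removing} we show that $\Phi$ obeys the same recursions as $Z$, up to a relative error $O(n^{-2})$. Hence the value of $Z/\Phi$ on a board is, very nearly, an average of its values on slightly smaller boards. We use this twice. In Section \ref{sec:rooks} we treat boards whose diagonals are likely to stay empty. There the averaging is a contraction, and this lets us replace queens by rooks. In Section \ref{sec:rga} we reduce the full board to that case with a random greedy algorithm. Sections \ref{sec:shape} and \ref{sec:proof} evaluate $\Phi$ for the full board.

Several ingredients have precedents. Random greedy algorithms were applied to queens in \cite{LS,BK,Simkin}, and a version guided by a fractional matching was analyzed by Kwan, Safavi and Wang \cite{KSW}. Lemma \ref{lem:crude} is a variant of the entropy bounds of Radhakrishnan \cite{Rad} and Luria \cite{Luria}. Using such a bound to discard unlikely runs of a greedy algorithm is in the spirit of Kwan \cite{Kwan}. The contraction in Section \ref{sec:rooks} is a correlation decay argument, as used for matchings in graphs in \cite{KK,BGKNT}.

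\subsection{Notation and terminology}

The chessboard is $[n]^2$, where $[n]=\{1,\ldots,n\}$ and $n$ is large. Position $(i,j)$ lies in row $i$ and column $j$. A \termdefine{line} is a row, a column or a diagonal, and $\mL$ is the set of all $6n-2$ lines. Two lines share at most one position.

For a vector $\theta$ indexed by lines and a set of lines $S$, we write $\theta(S)=\sum_{v\in S}\theta_v$. The indicator vector of $S$ is $\one_S$. The vector $\chi$ equals $1$ on rows, $-1$ on columns and $0$ on diagonals. Sums over $u\neq v$ run over ordered pairs. For a matrix $X$, we write $X[S]$ for the principal submatrix indexed by $S$, and $\|X\|$ for the largest absolute row sum. This is the operator norm on $\ell^\infty$ and, if $X$ is symmetric, also on $\ell^1$.

\section{Tilings and their predicted number}\label{sec:tilings}

It is convenient to record the empty diagonals of a configuration, so that every line is covered exactly once. We also allow rooks.

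\begin{definition}
A \termdefine{piece} is a subset of $\mL$ of one of three kinds. A \termdefine{queen} consists of the four lines through a position, a \termdefine{rook} of the row and column through a position, and a \termdefine{blank} of a single diagonal. A \termdefine{board} is a set $U\subseteq\mL$ with the same number $k=k(U)$ of rows and of columns. A \termdefine{tiling} of $U$ is a partition of $U$ into pieces. A \termdefine{weighting} assigns a number $w_f\geq0$ to each piece $f$, and we set
\[
Z(U,w)=\sum_{\mT\text{ a tiling of }U}\ \prod_{f\in\mT}w_f.
\]
\end{definition}

Let $w^\circ$ give weight $1/n$ to queens, $0$ to rooks and $1$ to blanks. Then $\mQ(n)=n^nZ(\mL,w^\circ)$.

When a board is under discussion, all lines and pieces are understood to lie in it. The letter $q$ always denotes a queen, and $w_d$ is the weight of the blank $\{d\}$. For every line $v$ and piece $f$,
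\begin{equation}\label{eq:recursion}
Z(U,w)=\sum_{g\ni v}w_gZ(U\setminus g,w),\qquad\frac{\partial Z(U,w)}{\partial w_f}=Z(U\setminus f,w).
\end{equation}

The \termdefine{degree} of $v$ in $(U,w)$ is $\deg(v)=\sum_{f\ni v}w_f$. The \termdefine{defect} of $(U,w)$ is $\max_v|\deg(v)-1|$, and $(U,w)$ is \termdefine{balanced} if its defect is $0$. Let $M_{uv}=\sum_{f\ni u,v}w_f$ for $u\neq v$, and let $M_{vv}=0$. The \termdefine{overlap} of two rows $r,r'$ is $\sum_c\min\{M_{rc},M_{r'c}\}$, where $c$ runs over the columns. The overlap of two columns is defined symmetrically.

\begin{definition}
Let $A\geq1$. The pair $(U,w)$ is \termdefine{$A$-regular} if:
\begin{enumerate}
\item $k\geq n/A$, and all degrees lie in $[1/A,A]$;
\item queens and rooks have weight at most $A/n$, and blanks have weight at least $1/A$;
\item every two rows, and every two columns, have overlap at least $1/A$.
\end{enumerate}
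It is \termdefine{regular} if it is $A$-regular for a constant $A$ independent of $n$. Implicit constants may depend on $A$. A regular pair is \termdefine{good} if its defect is at most $n^{-1/20}$.
\end{definition}

In a regular pair all entries of $M$ are $O(1/n)$. This gives the following.

\begin{obs}\label{obs:sub}
Let $(U,w)$ be $A$-regular and let $W\subseteq U$ be a board with $|U\setminus W|=o(n)$. Passing to $W$ changes degrees and overlaps by $O(|U\setminus W|/n)$, and $(W,w)$ is $2A$-regular.
\end{obs}

Our prediction involves the matrix
\[
H(U,w)=\sum_fw_f\one_f\one_f^T+\frac1{2k}\chi\chi^T,
\]
indexed by $U$. Every piece has $\chi(f)=0$, and therefore $H\chi=\chi$.

\begin{lem}\label{lem:inverse}
Let $(U,w)$ be regular and let $D$ be its diagonal matrix of degrees. The eigenvalues of $H=H(U,w)$ are bounded below by a positive constant, and all entries of $H^{-1}-D^{-1}$ are $O(1/n)$. In particular, $\|H^{-1}\|=O(1)$.
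\end{lem}

\begin{proof}
Let $\theta\in\R^U$ and $E=\theta^TH\theta=\sum_fw_f\theta(f)^2+\langle\chi,\theta\rangle^2/(2k)$. The blanks give $\sum_d\theta_d^2\leq AE$, where $d$ runs over the diagonals. A queen or rook $f$ with row $r$ and column $c$ satisfies $(\theta_r+\theta_c)^2\leq3\theta(f)^2+3\sum_{d\in f}\theta_d^2$. Hence the numbers $E_r=\sum_cM_{rc}(\theta_r+\theta_c)^2$ have sum $O(E)$. The overlap condition gives $(\theta_r-\theta_{r'})^2\leq2A(E_r+E_{r'})$. If $m$ is the mean of $\theta$ over the rows, it follows that $\sum_r(\theta_r-m)^2=O(E)$. Next,
\[
\sum_c\deg(c)(\theta_c+m)^2\leq2\sum_rE_r+2\sum_r\deg(r)(\theta_r-m)^2=O(E).
\]
Thus $\|\theta-m\chi\|_2^2=O(E)$. The projection of $\theta$ onto $\chi$ has squared norm at most $E$, so $\|\theta\|_2^2=O(E)$. This proves the first assertion.

The entries of $N=H-D$ are $O(1/n)$, so its columns have Euclidean norm $O(n^{-1/2})$. The second assertion now follows from $H^{-1}=D^{-1}-D^{-1}ND^{-1}+D^{-1}NH^{-1}ND^{-1}$.
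\end{proof}

For $\theta\in\R^U$, the \termdefine{rescaling} $w^\theta$ is the weighting $w^\theta_f=w_fe^{\theta(f)}$.

\begin{lem}\label{lem:rescale}
Let $(U,w)$ be good, with defect $\delta$ and degree vector $\deg$. There is $\theta\in\R^U$ such that $(U,w^\theta)$ is balanced, $\|\theta\|_\infty=O(\delta)$, and $\|\theta-H^{-1}(\one_U-\deg)\|_\infty=O(\delta^2)$.
\end{lem}

\begin{proof}
Let $R(\theta)=\sum_fw_f^\theta\one_f-\one_U+\chi\chi^T\theta/(2k)$. The Jacobian of $R$ is $H(U,w^\theta)$, and $\|H(U,w^\theta)-H\|=O(\|\theta\|_\infty)$ when $\|\theta\|_\infty\leq1$. The map $\theta\mapsto\theta-H^{-1}R(\theta)$ sends $0$ to $\theta_0=H^{-1}(\one_U-\deg)$. By Lemma \ref{lem:inverse}, it is $O(\delta)$-Lipschitz on the $\ell^\infty$-ball of radius $2\|\theta_0\|_\infty=O(\delta)$ about $0$. It therefore has a fixed point $\theta$ in this ball, and $\|\theta-\theta_0\|_\infty=O(\delta^2)$. Finally, $0=\langle\chi,R(\theta)\rangle=\langle\chi,\theta\rangle$, so the equation $R(\theta)=0$ says that $w^\theta$ is balanced.
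\end{proof}

The rescaling $w^\theta$ is balanced exactly when $\theta$ minimizes the convex function
\[
F_{U,w}(\theta)=\sum_fw_fe^{\theta(f)}-\theta(U)-|U|.
\]
By strict convexity of the exponential, all minimizers give the same weighting.

\begin{definition}
Suppose that $w$ has a rescaling $p$ such that $(U,p)$ is balanced and regular. Set
\begin{gather*}
\Psi(U,p)=\frac32\sum_qp_q^2+\frac12\log\det H(U,p),\\
\Phi(U,w)=\sqrt{4\pi k}\,\exp\big(\min F_{U,w}-\Psi(U,p)\big),\qquad\kappa(U,w)=\frac{Z(U,w)}{\Phi(U,w)}.
\end{gather*}
\end{definition}

By Lemma \ref{lem:rescale} this applies to all good pairs. Replacing $w$ by $w^\theta$ multiplies both $Z$ and $\Phi$ by $e^{\theta(U)}$, so $\kappa$ is invariant under rescaling. Sections \ref{sec:removing}--\ref{sec:rga} prove that the prediction $\Phi$ is accurate in the following sense.

\begin{thm}\label{thm:weighted}
Fix $A\geq1$. Let $(\mL,p)$ be balanced, where queens have weights in $[1/(An),A/n]$, rooks have weight $0$, and blanks have weight at least $1/A$. Then $\kappa(U,p)=1+O(1/n)$ for every board $U$ with $|\mL\setminus U|\leq A$.
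\end{thm}

We begin with a much weaker upper bound, which holds for every good pair.

\begin{lem}\label{lem:crude}
If $(U,w)$ is good then $\kappa(U,w)\leq\exp(O(n^{2/3}\log n))$.
\end{lem}

\begin{proof}
We may assume that $(U,w)$ is balanced. Put $\eta=n^{-1/3}$ and consider the following continuous-time process. As $s$ decreases from $1$ to $0$, each piece $g$ disjoint from those already selected is selected at rate $w_g(s+\eta)^{-|g|}$. Let $\mT$ be a tiling of positive weight, and let $(s_f)_{f\in\mT}$ be independent and uniform in $[0,1]$. The probability that the process selects exactly the pieces of $\mT$ is
\[
P(\mT)=\E\left[\prod_{f\in\mT}\frac{w_f}{(s_f+\eta)^{|f|}}\cdot\exp\left(-\sum_gw_g\int_0^1\frac{I_g(s)\,ds}{(s+\eta)^{|g|}}\right)\right],
\]
where $I_g(s)$ indicates that $s_f<s$ for all $f\in\mT$ meeting $g$. If $g$ meets $j$ pieces of $\mT$ then $\E I_g(s)=s^j$. When $j=|g|$, the integral has expectation at most $1$. Otherwise $g$ stands in the same position as a queen or rook of $\mT$. There are at most $2k$ such $g$, each has weight $O(1/n)$, and for each the integral has expectation $O(\eta^{-2})$. Also, $-\E\log(s_f+\eta)=1-O(\eta\log n)$. Jensen's inequality gives
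\[
P(\mT)\geq\exp\Big(|U|-\sum_gw_g-O(n^{2/3}\log n)\Big)\prod_{f\in\mT}w_f.
\]
Since $\sum_\mT P(\mT)\leq1$, we get $Z(U,w)\leq\exp(F_{U,w}(0)+O(n^{2/3}\log n))$. It remains to note that $\Psi(U,w)\leq O(1)$, because $\sum_qw_q^2=O(1)$ and $\log\det H\leq\tr(H-I)=1$.
\end{proof}

\section{Removing a piece}\label{sec:removing}

We now show that $\Phi$ nearly satisfies the second identity in \eqref{eq:recursion}. The first will follow from it.

\begin{prop}\label{prop:key}
Let $(U,p)$ be balanced and regular, and let $f\subseteq U$ be a piece, possibly of weight $0$. Then
\[
\frac{\Phi(U\setminus f,p)}{\Phi(U,p)}=\frac{\partial\log\Phi(U,w)}{\partial w_f}\bigg|_{w=p}+O(n^{-2})=1+O(1/n).
\]
\end{prop}

We fix some notation for the proof. Write $H=H(U,p)=I+M+\chi\chi^T/(2k)$ and $G=H^{-1}$. By Lemma \ref{lem:inverse}, the entries of $G-I$ are $O(1/n)$. Let $\iota=0$ if $f$ is a blank and $\iota=1$ otherwise. For a piece $g$ let $j_g=|g\cap f|$. At most two pieces have $j_g\geq2$, and their weights are $O(1/n)$. Since $p$ is balanced, $\sum_gp_gj_g=|f|$. Define
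\[
\psi=(I-G)\one_f,\qquad h=\sum_{v\in f}(G_{vv}-1),\qquad
\Gamma_g=\frac12\sum_{u\neq v\in g}G_{uv}+\begin{cases}3p_g&g\text{ a queen,}\\0&\text{otherwise,}\end{cases}
\]
and
\[
S_1=\sum_g\Gamma_gp_g\psi(g),\qquad S_2=\sum_g\Gamma_gp_gj_g.
\]
Each of $\|\psi\|_\infty$, $h$, $\Gamma_g$, $S_1$ and $S_2$ is $O(1/n)$. Moreover $H\psi=(H-I)\one_f=M\one_f$.

Let $U'=U\setminus f$. For $v\in U'$, the degree of $v$ in $(U',p)$ is $1-y_v$, where $y_v=\sum_{g\ni v,\,j_g\geq1}p_g=O(1/n)$. Let $p'=p^\theta$ be the balanced rescaling on $U'$ given by Lemma \ref{lem:rescale}, so that $\|\theta\|_\infty=O(1/n)$.

\begin{clm}\label{clm:theta}
As vectors on $U'$, we have $\|y-M\one_f\|_1=O(1/n)$ and $\|\theta-\psi\|_1=O(1/n)$.
\end{clm}

\begin{proof}
For $v\in U'$ we have $(M\one_f)_v=\sum_{g\ni v}p_gj_g$. This differs from $y_v$ only through pieces with $j_g\geq2$, which gives the first bound. Let $H'=H(U',p)$. Then $\|H'-H[U']\|=O(1/n)$, and the entries of $H$ between $U'$ and $f$ are $O(1/n)$. Hence $(H'\psi)_v=(M\one_f)_v+O(n^{-2})$ for $v\in U'$, and so $\|H'\psi-y\|_1=O(1/n)$. By Lemma \ref{lem:inverse}, $\|\psi-H'^{-1}y\|_1=O(1/n)$. By Lemma \ref{lem:rescale}, $\|\theta-H'^{-1}y\|_\infty=O(n^{-2})$.
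\end{proof}

\begin{clm}\label{clm:F}
$\min F_{U',p}-\min F_{U,p}=-\Gamma_f-h/2+O(n^{-2})$.
\end{clm}

\begin{proof}
We have $\min F_{U,p}=F_{U,p}(0)$ and
\[
F_{U',p}(0)-F_{U,p}(0)=|f|-\sum_{j_g\geq1}p_g=\sum_{j_g\geq1}p_g(j_g-1).
\]
The function $t\mapsto F_{U',p}(t\theta)$ has derivative $-\langle y,\theta\rangle$ at $0$ and derivative $0$ at $1$. Its third derivative on $[0,1]$ is $O(n^{-2})$. By the trapezoid rule and Claim \ref{clm:theta},
\[
\min F_{U',p}-F_{U',p}(0)=-\tfrac12\langle y,\theta\rangle+O(n^{-2})=-\tfrac12\langle M\one_f,\psi\rangle+O(n^{-2}).
\]
The last inner product may be taken over all of $U$, and then
\[
\langle M\one_f,\psi\rangle=\one_f^T(H-I)\one_f+\one_f^T(G-I)\one_f=\sum_gp_gj_g(j_g-1)+h+\sum_{u\neq v\in f}G_{uv}.
\]
For $j_g\geq1$, the total coefficient of $p_g$ is thus $(j_g-1)(2-j_g)/2$. This vanishes unless $g=f$ is a queen, in which case it is $-3$.
\end{proof}

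\begin{clm}\label{clm:Psi}
$\Psi(U',p')-\Psi(U,p)=S_1-S_2-h/2-\iota/(2k)+O(n^{-2})$.
\end{clm}

\begin{proof}
In this proof $\approx$ means equality up to $O(n^{-2})$. Let $\mN$ be the set of queens $q$ with $j_q=1$. Every queen or rook $g\subseteq U'$ has $p'_g-p_g=O(n^{-2})$, so
\begin{equation}\label{eq:squares}
\sum_{q\subseteq U'}p_q'^2-\sum_{q\subseteq U}p_q^2\approx2\sum_{q\subseteq U'}p_q(p'_q-p_q)-\sum_{q\in\mN}p_q^2.
\end{equation}

We treat the determinant in two steps. By Jacobi's identity,
\begin{equation}\label{eq:jacobi}
\log\det H[U']-\log\det H=\log\det G[f]\approx h.
\end{equation}
The matrix $G'=H[U']^{-1}$ is the Schur complement of $G[f]$ in $G$, so the entries of $G'-G[U']$ are $O(n^{-2})$.

Next let $\Delta=H(U',p')-H[U']$. Both $(U,p)$ and $(U',p')$ are balanced, so $\Delta=\Delta_1+\Delta_2+\Delta_3$, where $\Delta_1$ and $\Delta_2$ vanish on the diagonal and
\[
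(\Delta_1)_{uv}=-\sum_{\substack{g\ni u,v\\j_g\geq1}}p_g,\qquad(\Delta_2)_{uv}=\sum_{\substack{g\ni u,v\\g\subseteq U'}}(p'_g-p_g),\qquad\Delta_3=\frac{\iota\,\chi\chi^T}{2k(k-\iota)}.
\]
We have $\|\Delta_1\|=O(1/n)$, and the entries of $\Delta_2$ and $\Delta_3$ are $O(n^{-2})$. Therefore $\|G'\Delta\|=O(1/n)$, and the entries of $G'\Delta-\Delta_1$ are $O(n^{-2})$. The absolute values of the entries of $\Delta$, and of $\Delta_1$, sum to $O(1)$. Expanding the logarithm and using $|\tr X^m|\leq6n\|X\|^m$ for $m\geq3$, we obtain
\begin{equation}\label{eq:logdet}
\log\frac{\det H(U',p')}{\det H[U']}\approx\tr(G'\Delta)-\frac12\tr\big((G'\Delta)^2\big)\approx\sum_{u,v\in U'}G_{uv}\Delta_{uv}-\frac12\tr(\Delta_1^2).
\end{equation}
Each $q\in\mN$ accounts for six entries of $\Delta_1$, and there are at most two other nonzero entries. Thus $\tr(\Delta_1^2)\approx6\sum_{q\in\mN}p_q^2$. Since $G\chi=\chi$, we have $\sum_{u,v\in U'}\chi_uG_{uv}\chi_v=2k+O(1)$. So $\Delta_3$ contributes $\iota/k+O(n^{-2})$ to the last sum in \eqref{eq:logdet}. Combining \eqref{eq:squares}--\eqref{eq:logdet},
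\begin{equation}\label{eq:Psi}
\Psi(U',p')-\Psi(U,p)\approx\frac h2+\frac\iota{2k}+\sum_{g\subseteq U'}\Gamma_g(p'_g-p_g)-S_3,
\end{equation}
where
\[
S_3=\sum_{q\in\mN}p_q\Big(3p_q+\frac12\sum_{u\neq v\in q\setminus f}G_{uv}\Big).
\]

We have $p'_g-p_g=p_g(\theta(g)+O(n^{-2}))$, and $\sum_{g\subseteq U'}p_g|\theta(g)-\psi(g)|\leq\|\theta-\psi\|_1=O(1/n)$. The pieces meeting $f$ have total weight at most $4$. Hence the sum in \eqref{eq:Psi} is $S_1+O(n^{-2})$.

Finally, consider $S_2$. Pieces with $j_g\geq2$ contribute $O(n^{-2})$. If $g\cap f=\{v\}$, the pairs containing $v$ contribute $\sum_{u\in g\setminus\{v\}}G_{uv}$ to $\Gamma_g$. Separating these terms gives $S_2\approx S_3+\sum_{v\in f}(GM)_{vv}$. As $GM=I-G-\chi\chi^T/(2k)$, this says that $S_3\approx S_2+h+\iota/k$. Substituting into \eqref{eq:Psi} proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
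Removing $f$ changes $\log\sqrt{4\pi k}$ by $-\iota/(2k)+O(n^{-2})$. By Claims \ref{clm:F} and \ref{clm:Psi},
\begin{equation}\label{eq:ratio}
\log\frac{\Phi(U',p)}{\Phi(U,p)}=-\Gamma_f-S_1+S_2+O(n^{-2}).
\end{equation}
Now let $w$ vary near $p$. By the implicit function theorem, the solution near $0$ of the equation $R=0$ from the proof of Lemma \ref{lem:rescale} is a smooth function of $w$. Hence so is $\Phi(U,w)$. At $w=p$, the derivative of this solution with respect to $w_f$ is $-G\one_f=\psi-\one_f$. The balanced weight of a piece $g$ therefore has derivative $p_g(\psi(g)-j_g)$, plus $1$ if $g=f$. The diagonal of $H$ is the same for all balanced weightings, so $\Psi$ has derivative $\Gamma_f+S_1-S_2$. The derivative of $\min F_{U,w}$ is $1$, since the gradient of $F_{U,p}$ vanishes at $0$. Thus $\partial\log\Phi/\partial w_f=1-\Gamma_f-S_1+S_2$. Exponentiating \eqref{eq:ratio} completes the proof.
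\end{proof}

For a good pair $(U,w)$ define $\nu_f=w_f\Phi(U\setminus f,w)/\Phi(U,w)$. These numbers are invariant under rescaling.

\begin{lem}\label{lem:average}
Let $(U,w)$ be good, with defect $\delta$. Then $\nu_f=(1+O(\delta+1/n))w_f$ for every piece $f$, and for every $v\in U$,
\[
\kappa(U,w)=\sum_{f\ni v}\nu_f\,\kappa(U\setminus f,w),\qquad\sum_{f\ni v}\nu_f=1+O(n^{-2}).
\]
\end{lem}

\begin{proof}
The identity for $\kappa$ restates \eqref{eq:recursion}. Let $p$ be the balanced rescaling of $w$. By Proposition \ref{prop:key} and Lemma \ref{lem:rescale}, $\nu_f=(1+O(1/n))p_f$ and $p_f=(1+O(\delta))w_f$. Differentiating $\Phi(U,p^\theta)=e^{\theta(U)}\Phi(U,p)$ with respect to $\theta_v$ gives $\sum_{f\ni v}p_f\,\partial\log\Phi/\partial w_f=1$ at $w=p$. The last assertion now follows from Proposition \ref{prop:key}.
\end{proof}

\section{From queens to rooks}\label{sec:rooks}

Here we verify the prediction when all blanks have weight close to $1$.

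\begin{prop}\label{prop:light}
Fix $\gamma\in(0,1]$. Let $(U,p)$ be balanced and regular, with all overlaps at least $\gamma$ and all blanks of weight at least $1-\gamma/100$. Then $\kappa(U,p)=1+O(1/n)$.
\end{prop}

The main step is to show that $\kappa$ barely changes when a piece is removed.

\begin{lem}\label{lem:flat}
Under the hypotheses of Proposition \ref{prop:light}, every piece $f\subseteq U$ satisfies
\[
|\kappa(U\setminus f,p)-\kappa(U,p)|=O\big(n^{-2}(1+\kappa(U,p))\big).
\]
\end{lem}

\begin{proof}
We omit $p$ from the notation. For $1\leq j\leq L\coloneqq\lfloor n^{3/4}\rfloor$, let $\mU_j$ be the set of boards $W\subseteq U$ with $|U\setminus W|\leq4j$. By Observation \ref{obs:sub} they are all good, with a common regularity constant. Let $m_j$ be the maximum of $\kappa$ on $\mU_j$. We consider the maximum of $|\kappa(W)-\kappa(W')|$ over three kinds of pairs $W,W'\in\mU_j$:
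\begin{itemize}
\item $E_j$, where $W'$ arises from $W$ by exchanging a row for a row, or a column for a column;
\item $D_j$, where $W'$ arises by deleting a diagonal;
\item $R_j$, where $W'$ arises by deleting a row and a column.
\end{itemize}
An empty maximum is $0$.

Let $j<L$ and $v\in W\in\mU_j$. Choose a piece $g$ with $v\in g\subseteq W$, with probability proportional to $\nu_g$ (computed in $W$). By Lemma \ref{lem:average}, each such $g$ has probability $(1+o(1))p_g$, and
\begin{equation}\label{eq:mean}
\kappa(W)=\E\,\kappa(W\setminus g)+O(n^{-2}m_j).
\end{equation}
We claim that
\begin{align*}
E_j&\leq(1-\gamma/2)E_{j+1}+4D_{j+1}+O(n^{-2}m_j),\\
D_j&\leq(\gamma/50)(R_{j+1}+D_{j+1})+O(n^{-2}m_j),\\
R_j&\leq E_{j+1}+2D_{j+1}+O(n^{-2}m_j).
\end{align*}

For the first inequality, let $W=V\cup\{r\}$ and $W'=V\cup\{r'\}$ with $r,r'$ rows; columns are treated in the same way. Apply \eqref{eq:mean} to $(W,r)$ and to $(W',r')$, obtaining random pieces $g,g'$ with columns $c,c'$. The overlap of $r$ and $r'$ in $U$ is at least $\gamma$, and only weight $o(1)$ through either row is lost in passing to $W$ or $W'$. So we can couple $g$ and $g'$ to have $c=c'$ with probability at least $\gamma/2$. Now $\kappa(W\setminus g)$ is within $2D_{j+1}$ of $\kappa(V\setminus\{c\})$, and $\kappa(W'\setminus g')$ is within $2D_{j+1}$ of $\kappa(V\setminus\{c'\})$. The boards $V\setminus\{c\}$ and $V\setminus\{c'\}$ coincide if $c=c'$, and otherwise differ by an exchange.

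For the second, let $W'=W\setminus\{d\}$ and take $v=d$. With probability at least $1-\gamma/50$ we have $W\setminus g=W'$. Otherwise $W\setminus g$ arises from $W'$ by deleting a row, a column and a diagonal. For the third, let $W'=W\setminus\{r,c\}$ and take $v=r$. Then $W\setminus g$ arises from $W'$ by at most one exchange and the deletion of at most two diagonals.

Put $\Lambda_j=\max\{E_j,16D_j/\gamma,R_j/2\}$. The three inequalities give
\[
\Lambda_j\leq(1-\gamma/4)\Lambda_{j+1}+O(n^{-2}m_j).
\]
Every board in $\mU_j$ is reached from $U$ by at most $4j$ deletions within $\mU_j$, so $m_j\leq\kappa(U)+8j\Lambda_j$. Consequently $\Lambda_j\leq(1-\gamma/5)\Lambda_{j+1}+O(n^{-2}\kappa(U))$. We iterate this and bound $\Lambda_L$ by Lemma \ref{lem:crude}:
\[
\Lambda_1\leq(1-\gamma/5)^{L-1}e^{O(n^{2/3}\log n)}+O(n^{-2}\kappa(U))=O\big(n^{-2}(1+\kappa(U))\big).
\]
Since $|\kappa(U\setminus f)-\kappa(U)|\leq R_1+2D_1$, the lemma follows.
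\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:light}]
Let $p(0)$ give weight $0$ to queens, $1/k$ to rooks and $1$ to blanks. This is balanced on $U$, and $Z(U,p(0))=k!/k^k$. We have $\min F_{U,p(0)}=-k$. The only nonzero eigenvalues of the corresponding matrix $M$ are $1$ and $-1$, the latter with eigenvector $\chi$, so $\det H(U,p(0))=2$. Thus $\Phi(U,p(0))=\sqrt{2\pi k}\,e^{-k}$, and Stirling's formula gives $\kappa(U,p(0))=1+O(1/n)$.

The weightings $p(t)=(1-t)p(0)+tp$ satisfy the hypotheses of the proposition uniformly for $t\in[0,1]$. With all terms evaluated at $p(t)$, \eqref{eq:recursion} gives
\[
\frac d{dt}\kappa(U)=\sum_f\big(p_f-p_f(0)\big)\left(\kappa(U\setminus f)\frac{\Phi(U\setminus f)}{\Phi(U)}-\kappa(U)\frac{\partial\log\Phi(U)}{\partial w_f}\right).
\]
By Proposition \ref{prop:key} and Lemma \ref{lem:flat}, the last factor is $O(n^{-2}(1+\kappa(U)))$. Also $\sum_f|p_f-p_f(0)|=O(n)$. Hence $\log(1+\kappa(U,p(t)))$ has derivative $O(1/n)$, and the proposition follows.
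\end{proof}

\section{Random queens}\label{sec:rga}

In this section we prove Theorem \ref{thm:weighted}. We place random queens until only a small constant fraction of the rows remains, at which point Proposition \ref{prop:light} applies. The analysis uses the differential equation method \cite{Wormald}.

Let $A$, $p$ and $U$ be as in the theorem, and set
\[
\gamma=\frac1{2A^5},\qquad\varepsilon=\frac\gamma{100A},\qquad t_0=n-k(U),\qquad T=\lceil(1-\varepsilon)n\rceil.
\]
We will construct boards $U(t)$ with $n-t$ rows, starting from $U(t_0)=U$. For $v\in\mL$, let $\lambda_v=\sum_{q\ni v}p_q$, where the sum is over the whole chessboard. Thus $\lambda_v=1$ for rows and columns, and $\lambda_d=1-p_d$ for diagonals. For $t\leq T$ define
\[
s(t)=1-\frac tn,\qquad\sigma_v(t)=1-\frac{\lambda_vt}n,\qquad\xi(t)=e^{Bt/n}n^{-1/10},
\]
where the constant $B$ will be chosen later. We expect line $v$ to survive until time $t$ with probability about $\sigma_v(t)$. Note that $\sigma_v(t)\geq s(t)\geq\varepsilon/2$, and that $\sigma_d(t)\geq1/A$ for diagonals. Let $w(t)$ be the rescaling of $p$ given by
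\[
w_q(t)=\frac{s(t)\,p_q}{\prod_{v\in q}\sigma_v(t)},\qquad w_d(t)=\frac{p_d}{\sigma_d(t)}.
\]

For $S\subseteq\mL$, let $Y_S(t)=\prod_{v\in S}\sigma_v(t)^{-1}$ if $S\subseteq U(t)$, and $Y_S(t)=0$ otherwise. We track two kinds of \termdefine{statistics}, each with a \termdefine{target} value.
\begin{itemize}
\item For $v\in\mL$, let $X_v(t)=\sum_{q\ni v}p_qY_{q\setminus\{v\}}(t)$, summed over the whole chessboard. Its target is $\lambda_v$.
\item For distinct rows $r,r'\in\mL$, let $X_{r,r'}(t)=\frac1n\sum_cY_{S(c)}(t)$. Here $S(c)$ consists of column $c$ and the four diagonals through its intersections with $r$ and $r'$. The target is $1$. We define the same statistic for pairs of columns.
\end{itemize}

\begin{clm}\label{clm:good}
Suppose that at time $t\leq T$ every statistic is within $2\xi(t)$ of its target. Then $(U(t),w(t))$ is good, with a regularity constant depending only on $A$. Its defect is at most $2\xi(t)$ and its overlaps are at least $3\gamma/2$.
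\end{clm}

\begin{proof}
The degree of $v\in U(t)$ is $(1-\lambda_v+sX_v)/\sigma_v=1+s(X_v-\lambda_v)/\sigma_v$. This bounds the defect. Let $r,r'\in U(t)$ be rows. If $S(c)\subseteq U(t)$, then the queens of column $c$ in rows $r$ and $r'$ lie in $U(t)$, and each has weight at least $1/(Ans)\geq Y_{S(c)}/(A^5n)$. So the overlap is at least $X_{r,r'}/A^5\geq3\gamma/2$. The same holds for columns. Finally, $k(U(t))\geq\varepsilon n/2$, $w_q(t)\leq2A^3/(\varepsilon n)$ and $w_d(t)\geq1/A$.
\end{proof}

The claim shows that the following algorithm is well defined.

\begin{algorithm}\label{alg:rga}
Set $U(t_0)=U$. For $t=t_0,\ldots,T$:
\begin{itemize}
\item If some statistic differs from its target by more than $\xi(t)$, abort.
\item Otherwise, if $t<T$, choose a queen $q\subseteq U(t)$ with probability proportional to $\nu_q$, computed in $(U(t),w(t))$. Set $U(t+1)=U(t)\setminus q$.
\end{itemize}
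\end{algorithm}

Let $\tau\leq T$ be the time at which the algorithm ends. Each statistic is a sum of at most $n$ terms of size $O(1/n)$, and each line is involved in at most two of them. In one step at most eight terms drop to zero, and the others are multiplied by $1+O(1/n)$. So the statistics change by $O(1/n)$ per step. In particular, Claim \ref{clm:good} applies at time $\tau$ even if the algorithm aborts.

\begin{clm}\label{clm:abort}
For a suitable constant $B$, Algorithm \ref{alg:rga} aborts with probability $\exp(-\Omega(n^{4/5}))$.
\end{clm}

\begin{proof}
Condition on the history up to a time $t<\tau$. The implicit constants below do not depend on $B$, provided $n$ is large in terms of $B$. Rooks have weight $0$, so summing Lemma \ref{lem:average} over the rows gives $\sum_q\nu_q=(1+O(n^{-2}))sn$. Hence $q$ is chosen with probability $(1+O(\xi))w_q(t)/(sn)$. A line $v\in U(t)$ is therefore removed with probability
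\[
(1+O(\xi))\frac{X_v}{n\sigma_v}=\frac{\lambda_v}{n\sigma_v}+O\left(\frac\xi n\right),
\]
and two given lines are both removed with probability $O(n^{-2})$. On the other hand, $\sigma_v(t+1)/\sigma_v(t)=1-\lambda_v/(n\sigma_v(t))$. It follows that $\E Y_S(t+1)=(1+O(\xi/n))Y_S(t)$ whenever $|S|\leq5$. Thus the expected change of every statistic is at most $B_0\xi(t)/n$ in absolute value, where $B_0$ depends only on $A$.

Take $B=2B_0$. The conditional expected changes of a statistic before time $\tau$ then sum to at most $\xi(\tau)/2$ in absolute value. At time $t_0$ all statistics are within $O(1/n)$ of their targets. So the algorithm aborts only if the martingale part of some statistic, stopped at $\tau$, exceeds $n^{-1/10}/3$ in absolute value. This martingale has at most $n$ increments, each of size $O(1/n)$. The claim follows from the Azuma--Hoeffding inequality and a union bound over the $O(n^2)$ statistics.
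\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
Let $\kappa_t=\kappa(U(t),p)=\kappa(U(t),w(t))$. For $t<\tau$, summing Lemma \ref{lem:average} over the rows shows that the conditional expectation of $\kappa_{t+1}$ is $(1+O(n^{-2}))\kappa_t$. Since $\kappa_t\geq0$ and there are at most $n$ steps,
\[
\E\kappa_\tau=(1+O(1/n))\,\kappa(U,p).
\]

Suppose that the algorithm does not abort. Since $\sigma_d\geq p_d\geq1/A$, every blank in $U(T)$ satisfies
\[
1-w_d(T)=\frac{s(T)\lambda_d}{\sigma_d(T)}\leq\varepsilon(A-1)=\frac\gamma{100}-\varepsilon.
\]
By Claim \ref{clm:good} and Lemma \ref{lem:rescale}, balancing $w(T)$ multiplies each weight by $1+o(1)$. The result satisfies the hypotheses of Proposition \ref{prop:light}, and so $\kappa_\tau=1+O(1/n)$.

If the algorithm aborts then $\kappa_\tau\leq\exp(O(n^{2/3}\log n))$ by Lemma \ref{lem:crude}. By Claim \ref{clm:abort}, this case contributes $\exp(-\Omega(n^{4/5}))$ to the expectation. Hence $\E\kappa_\tau=1+O(1/n)$.
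\end{proof}

\section{The limit shape}\label{sec:shape}

To apply Theorem \ref{thm:weighted} we must balance $w^\circ$. From now on the board is $\mL$, and we write $w=w^\circ$ and $F=F_{\mL,w}$. We identify position $(i,j)$ with the square of side $1/n$ centered at $(x_i,x_j)$. Row $i$ and column $i$ have \termdefine{coordinate} $x_i$, and the diagonals through $(i,j)$ have coordinates $x_i\pm x_j$.

Given a solution $(a,b)$ of \eqref{eq:EL}, define $\bar\theta\in\R^\mL$ as follows. If $v$ has coordinate $z$, then
\[
\bar\theta_v=n\int_{-1/(2n)}^{1/(2n)}\log a(z+t)\,dt\qquad\text{or}\qquad\bar\theta_v=n\int_{-1/n}^{1/n}(1-n|t|)\log b(z+t)\,dt,
\]
the first for rows and columns and the second for diagonals. With this choice, $\bar\theta(q)$ is exactly the mean of $\log\rho$ over the square of $q$.

\begin{prop}\label{prop:shape}
The system \eqref{eq:EL} has exactly one positive, even, continuous solution $(a,b)$, and this solution is Lipschitz. The function $F$ has a minimizer $\theta^*$ with $\|\theta^*-\bar\theta\|_\infty=O(1/n)$.
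\end{prop}

We first solve the discrete problem, and then pass to the limit.

\begin{clm}\label{clm:bounded}
$F$ has a minimizer $\theta^*$ that is invariant under the symmetries of the square and satisfies $\|\theta^*\|_\infty=O(1)$.
\end{clm}

\begin{proof}
We begin by finding a balanced weighting comparable to $w$. Let $\beta>0$ be a small constant, and give the queen at $(i,j)$ the weight $\hat w_q=(1-\beta\cos(2\pi x_i)\cos(2\pi x_j))/n$. These weights sum to $1$ along each row and column. Along a diagonal with coordinate $z$ they sum to $1-|z|-\beta\varphi(z)+O(1/n)$, where $\varphi$ is continuous and $\varphi(0)=1/2$. For small $\beta$ these sums are at most $1-\Omega(1)$. Give the remaining weight to the blanks, and weight $0$ to the rooks. Then $\hat w$ is balanced and $\hat w_f=\Theta(w_f)$ for all $f$. Hence
\[
F(\theta)+|\mL|=\sum_f\big(w_fe^{\theta(f)}-\hat w_f\theta(f)\big)\geq\sum_f\hat w_f|\theta(f)|-O(n).
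\]
So $F$ is a coercive function of the vector $(\theta(f))_{w_f>0}$, and attains its minimum. By convexity, averaging a minimizer over the symmetries gives an invariant minimizer $\theta^*$.

Since $F(\theta^*)\leq F(0)$, we have $\sum_f\hat w_f|\theta^*(f)|=O(n)$. The blanks give $\sum_d|\theta^*_d|=O(n)$, and then the queens give $\sum_{r,c}|\theta^*_r+\theta^*_c|=O(n^2)$. By symmetry, $\theta^*$ has the same mean $m$ on rows as on columns. The last bound implies that $m=O(1)$ and $\sum_r|\theta^*_r+m|=O(n)$. Therefore $\|\theta^*\|_1=O(n)$.

As $w^{\theta^*}$ is balanced,
\[
e^{-\theta^*_v}=\frac1n\sum_{q\ni v}e^{\theta^*(q\setminus\{v\})}+\begin{cases}1&v\text{ a diagonal,}\\0&\text{otherwise.}\end{cases}
\]
For a diagonal, the right side is at least $1$. For a row or column it is at least $\exp(-\|\theta^*\|_1/n)$, by Jensen's inequality. So $\theta^*_v\leq O(1)$ for all $v$. But then the right side is $O(1)$ for all $v$, which bounds $\theta^*$ from below.
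\end{proof}

\begin{clm}\label{clm:stable}
Suppose that $\|\theta\|_\infty=O(1)$ and that $(\mL,w^\theta)$ has defect $\delta$. Then $\|\theta-\theta^*-m\chi\|_\infty=O(\delta)$, where $m=\langle\chi,\theta-\theta^*\rangle/(2n)$.
\end{clm}

\begin{proof}
Let $\tilde w=\int_0^1w^{\theta^*+t(\theta-\theta^*)}\,dt$. Then $\tilde w_f=\Theta(w_f)$, so $(\mL,\tilde w)$ is regular. The degree vectors of $w^\theta$ and $w^{\theta^*}$ differ by
\[
\sum_f\tilde w_f\one_f\one_f^T(\theta-\theta^*)=H(\mL,\tilde w)(\theta-\theta^*-m\chi).
\]
Now apply Lemma \ref{lem:inverse}.
\end{proof}

\begin{clm}\label{clm:lipschitz}
The values of $\theta^*$ on adjacent parallel lines differ by $O(1/n)$.
\end{clm}

\begin{proof}
For each line $v$ other than row $n$, let $v^+$ be its translate under $(i,j)\mapsto(i+1,j)$; columns are fixed. Put $\theta_v=\theta^*_{v^+}$, or $\theta_v=0$ if $v^+$ misses the chessboard. On row $n$, choose $\theta$ so that this row has degree $1$ under $w^\theta$. Then $\|\theta\|_\infty=O(1)$. For $i<n$, the queen at $(i,j)$ has the same weight under $w^\theta$ as the queen at $(i+1,j)$ has under $w^{\theta^*}$. So the degree of $v$ under $w^\theta$ and that of $v^+$ under $w^{\theta^*}$ differ by the weights of at most two queens. If $v^+$ misses the chessboard, then $v$ is a diagonal with one position and its blank has weight $1$. Thus $w^\theta$ has defect $O(1/n)$. Apply Claim \ref{clm:stable}. Since $\theta-\theta^*$ vanishes on columns, we get $m=O(1/n)$ and $\|\theta-\theta^*\|_\infty=O(1/n)$. This proves the claim for rows and diagonals, and columns follow by symmetry.
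\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shape}]
By symmetry, $\theta^*$ is described by two even functions of the coordinate, one for rows and columns and one for diagonals. Extend them to $J$ and $[-1,1]$, linearly between coordinates and as constants near the ends. By Claims \ref{clm:bounded} and \ref{clm:lipschitz}, the extensions are bounded and Lipschitz, uniformly in $n$. Along a subsequence they converge uniformly to even Lipschitz functions $\log a$ and $\log b$. The equations $\deg(v)=1$ converge to \eqref{eq:EL}. This proves existence.

Now take any positive, even, continuous solution. The degrees of $w^{\bar\theta}$ are, up to $o(1)$, Riemann sums for the left sides of \eqref{eq:EL}. So $w^{\bar\theta}$ has defect $o(1)$. Both $\bar\theta$ and $\theta^*$ are orthogonal to $\chi$, and Claim \ref{clm:stable} gives $\|\bar\theta-\theta^*\|_\infty=o(1)$. As $\theta^*$ does not depend on the solution, the solution is unique. It is therefore Lipschitz, so the defect is in fact $O(1/n)$. A second application of Claim \ref{clm:stable} finishes the proof.
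\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:local}}\label{sec:proof}

Let $p=w^{\theta^*}$. By Proposition \ref{prop:shape}, the queen $q$ at $(i,j)$ has weight
\begin{equation}\label{eq:p}
p_q=\frac{\rho(x_i,x_j)}n+O(n^{-2}),
\end{equation}
and $p$ satisfies the hypotheses of Theorem \ref{thm:weighted}. Since $\mQ(n)=n^nZ(\mL,w)$ and $\kappa(\mL,w)=\kappa(\mL,p)$,
\begin{equation}\label{eq:finite}
\mQ(n)=\left(1+O\left(\frac1n\right)\right)n^n\sqrt{\frac{4\pi n}{\det H(\mL,p)}}\,\exp\Big(\min F-\frac32\sum_qp_q^2\Big).
\end{equation}
By \eqref{eq:p}, $\sum_qp_q^2=\int_{J^2}\rho^2+O(1/n)$. Two terms remain to be evaluated.

\begin{clm}\label{clm:minF}
$\min F=-\alpha n+O(1/n)$.
\end{clm}

\begin{proof}
The gradient of $F$ vanishes at $\theta^*$, so Proposition \ref{prop:shape} gives $F(\bar\theta)=\min F+O(1/n)$. With $\phi(t)=e^t-t-1$,
\[
F(\bar\theta)=\frac1n\sum_qe^{\bar\theta(q)}-2n\Big(1+\int_J\log a\Big)+\sum_d\phi(\bar\theta_d).
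\]
If a random variable $X$ is bounded and varies by $O(1/n)$, then $\E e^X=e^{\E X}+O(n^{-2})$, and likewise for $\phi$. The first term is therefore $n\int_{J^2}\rho+O(1/n)=n+O(1/n)$.

For the last term, consider the tent functions $\max\{0,1-n|t-z|\}$, where $z$ runs over the coordinates of the diagonals in one direction. They sum to $1$ on $[-1,1]$, except within $1/n$ of the endpoints. There $\phi(\log b)=O(n^{-2})$, because $b(\pm1)=1$. So the last term is $2n\int_{-1}^1\phi(\log b)+O(1/n)$. Integrating \eqref{eq:EL} shows that $\int_{-1}^1b=1$, whence $\int_{-1}^1\phi(\log b)=-1-\int_{-1}^1\log b$. Adding the three terms proves the claim.
\end{proof}

For a self-adjoint Hilbert--Schmidt operator $N$ with eigenvalues $\mu$, the regularized Fredholm determinant is the convergent product $\det_2(I+N)=\prod_\mu(1+\mu)e^{-\mu}$. If $E$ is another such operator and $N(t)=N+tE$, then wherever $I+N(t)$ is positive and invertible,
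\begin{equation}\label{eq:det2}
\frac d{dt}\log{\det}_2(I+N(t))=-\tr\big(N(t)(I+N(t))^{-1}E\big);
\end{equation}
see \cite[Chapter 9]{Simon} for background.

\begin{clm}\label{clm:det}
The operator $K$ has $-1$ as a simple eigenvalue, and all its other eigenvalues are larger. Moreover, $\det H(\mL,p)=(1+O(1/n))\,e\mD$.
\end{clm}

\begin{proof}
Color the diagonals through $(i,j)$ according to the parity of $i+j$. To a line $v\in\mL$ with coordinate $z$ we assign a set $\Omega_v\subseteq\Omega$ of lines parallel to it. For a row or column, take those with coordinate within $1/(2n)$ of $z$. For a diagonal, take those of the same color with coordinate within $1/n$ of $z$. These sets have measure $1/n$, are disjoint up to null sets, and cover all but measure $2/n$ of $\Omega$.

Write $H=H(\mL,p)$. Let $N_n$ be the kernel that equals $n(H-I)_{uv}$ on $\Omega_u\times\Omega_v$ and vanishes elsewhere. As an operator, it has the same nonzero eigenvalues as $H-I$. Since $\tr(H-I)=1$, we have $\det H=e\det_2(I+N_n)$.

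Define $\chi$ on $\Omega$ in the same way as on $\mL$, and let $N(\ell,\ell')=K(\ell,\ell')+\chi(\ell)\chi(\ell')/2$. Two non-parallel lines of the chessboard, when extended, cross at a lattice point unless they are diagonals of different colors. Together with \eqref{eq:p} this shows that $E=N_n-N$ is $O(1/n)$, except at pairs that cross within $O(1/n)$ of the boundary of $J^2$ or that involve the uncovered part of $\Omega$. The exceptional pairs have measure $O(1/n)$, and $E$ is bounded. Hence $E$ has $L^1$-norm $O(1/n)$, and its Hilbert--Schmidt norm tends to $0$.

By Lemma \ref{lem:inverse}, the operators $I+N_n$ are bounded below by a positive constant. The same then holds for $I+N$, and for $I+N(t)$ with $N(t)=N+tE$ and $0\leq t\leq1$. By \eqref{eq:EL} we have $K\chi=-\chi$, and $N-K$ is the orthogonal projection onto $\chi$. This proves the first assertion, and shows that $\det_2(I+N)=\mD>0$.

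Finally, $N(t)(I+N(t))^{-1}=N(t)-N(t)(I+N(t))^{-1}N(t)$ has a uniformly bounded kernel, by the Cauchy--Schwarz inequality. So the right side of \eqref{eq:det2} is $O(1/n)$. Integrating over $[0,1]$ gives $\det_2(I+N_n)=(1+O(1/n))\mD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Substitute Claims \ref{clm:minF} and \ref{clm:det} into \eqref{eq:finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $q_1,\ldots,q_m$ be the queens at the positions of $S$, and let $U_i=\mL\setminus(q_1\cup\cdots\cup q_i)$. All $n$-queens configurations have the same weight under $p$. By Theorem \ref{thm:weighted}, the probability in question is
\[
\frac{Z(U_m,p)}{Z(\mL,p)}\prod_{i=1}^mp_{q_i}=\left(1+O\left(\frac1n\right)\right)\prod_{i=1}^mp_{q_i}\frac{\Phi(U_i,p)}{\Phi(U_{i-1},p)}.
\]
Each pair $(U_{i-1},p)$ has defect $O(1/n)$. By Lemma \ref{lem:average} the $i$th factor is $(1+O(1/n))p_{q_i}$, and \eqref{eq:p} completes the proof.
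\end{proof}

\section{Concluding remarks}

\begin{itemize}
\item We have not computed $C$ rigorously. For $24\leq n\leq27$, the known values of $\mQ(n)$ \cite{OEIS} give ratios $\mQ(n)/(\sqrt n\,(ne^{-\alpha})^n)$ between $6.3$ and $6.4$. It should be possible to evaluate \eqref{eq:constants} to high precision by methods like those of \cite{NAB}.

\item We do not know whether the error term in Theorem \ref{thm:main} has an expansion in powers of $1/n$, or whether the parity of $n$ would appear in its coefficients.

\item For the toroidal problem, Bowtell and Keevash \cite{BK} proved that there are $((1+o(1))ne^{-3})^n$ configurations when $n$ is coprime to $6$. Our argument does not sharpen this. On the torus every diagonal is occupied, whereas the proofs of Lemma \ref{lem:inverse} and Proposition \ref{prop:light} both rely on blanks.
\end{itemize}

\end{document}
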